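\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{A polynomial log-Sobolev inequality for the\\
near-critical $\varphi^4_2$ and $\varphi^4_3$ measures}
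\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bauerschmidt and Dagallier deduced from the Ding--Song--Sun (DSS) inequality that the continuum
$\varphi^4_2$ and $\varphi^4_3$ measures satisfy a log-Sobolev inequality whenever the
susceptibility $\chi$ is finite. Their bound on the inverse constant is exponential in $\chi$.
We prove a polynomial bound, with a universal exponent, for every coupling constant and throughout
the high temperature phase. In particular, the dynamical critical exponent of $\varphi^4_3$ is finite.
The proof uses spatial translations as paths in configuration space and requires no knowledge of
static critical exponents. It applies to all potentials in the GHS class that satisfy an ultraviolet bound.
\end{abstract}

\section{Log-Sobolev inequality with polynomial dependence on the susceptibility}

Let $d\in\{2,3\}$ and $\Lambda=(\epsilon\Z/L\Z)^d$, where $L$ is an integer and
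$1/\epsilon\in\{2,4,8,\dots\}$. We write $\int dx=\epsilon^d\sum_x$, denote by $(\cdot,\cdot)$ and
$\|\cdot\|$ the inner product and norm of $L^2(\Lambda)$, and by
$\nabla_x=\epsilon^{-d}\partial/\partial\varphi_x$ the corresponding gradient. With $\Delta$ the lattice
Laplacian of mesh $\epsilon$, consider
\begin{equation}\label{e:nu}
\nu(d\varphi)\propto\exp\Big[-\frac12(\varphi,-\Delta\varphi)-\int V(\varphi_x)\,dx\Big]d\varphi,
\qquad \chi=\int\nu(\varphi_0\varphi_x)\,dx .
\end{equation}
The log-Sobolev constant $\gamma$ is the largest constant such that, for all $f>0$,
\begin{equation}
\ent_\nu f\le\frac1{2\gamma}I_\nu(f),\qquad I_\nu(f)=\nu\big(\|\nabla f\|^2/f\big).
\end{equation}
It is a lower bound for the spectral gap of the Langevin dynamics of $\nu$, and the test function
$\int\varphi$ shows that this gap is at most $1/\chi$. Our aim is to reverse the inequality
$\chi\le1/\gamma$ up to a power.

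The $\varphi^4_d$ measure with coupling $\lambda>0$ and mass parameter $\mu\in\R$ corresponds to
\begin{equation}
V(\varphi)=\frac\lambda4\varphi^4+\frac{\mu+a^\epsilon(\lambda)}2\varphi^2,\qquad
a^\epsilon(\lambda)=-3\lambda G(0)+6\lambda^2\int G^3,\qquad G=(1-\Delta)^{-1}(0,\cdot).
\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $p$ with the following property. For all $\lambda>0$ and $\mu_0\in\R$
there is $C$ such that, for the $\varphi^4_d$ measure with any $\mu\ge\mu_0$,
\begin{equation}\label{e:main}
\frac1\gamma\le C(1+\chi)^p\qquad\text{provided that}\qquad\min(L,1/\epsilon)\ge C(1+\chi)^p .
\end{equation}
\end{theorem}

The proviso disappears in the continuum and infinite-volume limit. Let $\chi(\mu)$ and $\tau(\mu)$
be the values of $\limsup_{L\to\infty}\limsup_{\epsilon\to0}$ of $\chi$ and of $1/\gamma$, and let
$\mu_c(\lambda)=\inf\{\mu:\chi(\mu)<\infty\}$, which is finite (see \cite{BD}). Then
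\begin{equation}\label{e:cor}
\forall\mu>\mu_c(\lambda),\qquad\chi(\mu)\le\tau(\mu)\le C_\lambda(1+\chi(\mu))^p,
\end{equation}
and the same holds for the relaxation time of the dynamical $\varphi^4_d$ model. Critical slowing down is
thus at most polynomial. This is the finiteness of the dynamical critical exponent predicted by
dynamical scaling theory \cite{HH}.

Theorem~\ref{thm:main} is a special case of the next statement. We assume from now on that $V\in C^3$
is even, that $V(\varphi)/\varphi^2\to\infty$ at infinity, and that $V'$ is convex on $[0,\infty)$,
which is the Griffiths--Hurst--Sherman (GHS) condition of \cite{EMN}. Let $\chi_s$ be the
susceptibility for the potential $V+\frac s2\varphi^2$.

\begin{theorem}\label{thm:ghs}
Assume that, for some $M\ge1$,
\begin{equation}\label{e:UV}
\forall s\ge M,\qquad\chi_s\le s^{-1}+M^{1/2}s^{-3/2}.
\end{equation}
Then \eqref{e:main} holds with an absolute constant $p$ and with $C$ depending only on $M$.
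\end{theorem}

\begin{remark}
By the Brascamp--Lieb inequality, \eqref{e:UV} holds if $V''$ is bounded below uniformly in $\epsilon$.
An example is the sinh-Gordon potential of \cite{ShG} with a negative mass term.

A lower bound on $L$ is necessary in \eqref{e:main}: at low temperature $\chi=O(L^d)$, whereas the gap is
exponentially small \cite{CGW}. The lower bound on $1/\epsilon$ is required by our method, so we prove
nothing about the critical Ising model on $\Z^3$. The exponent $p$ that we obtain is far from the
expected one.
\end{remark}

The closest earlier result is that of Bauerschmidt and Dagallier \cite{BD}, who proved that
$\tau(\mu)<\infty$ for all $\mu>\mu_c$. They combined the Polchinski equation (see \cite{BBD}) with the
correlation inequality of Ding, Song and Sun \cite{DSS}, since extended to the GHS class by
Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD}; see also \cite{Ho}. This gives a bound of
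the form $\exp(C\int_0^1\chi_s\,ds)$. It is polynomial under the mean-field bound $\chi_s\le C/s$, as
for the Ising model in $d\ge5$ \cite{BDIsing}, but the mean-field bound is expected to fail for $d<4$.
Polynomial bounds were also obtained for the planar Ising model, from crossing estimates \cite{LS}, and
for hierarchical models \cite{BB}. We know of no earlier polynomial bound for a short-range model in the
three-dimensional Ising universality class.

The main idea is that a continuum field can be moved continuously, and without changing its law, by
translating it. Seen through a fixed box, the field becomes an almost independent copy of itself once the
translation exceeds the size of the box and the correlation length. This path of polynomial length must
cross every bottleneck, so the Langevin dynamics of the \emph{marginal} on the box mixes in polynomial
time (Section~\ref{sec:transl}). We transfer this to the true dynamics using the comparison principle for
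cooperative systems, first in equilibrium and then, by slowly lowering an external field, from extreme
initial conditions (Section~\ref{sec:comp}). The DSS inequality provides the locality and the control of
large fields needed throughout. The remaining steps adapt known tools: Holley's finite-time criterion for
attractive systems \cite{Hol}, in a form based on the Helffer--Sj\"ostrand representation \cite{HS}, and
the martingale method of Lu and Yau \cite{LY}.

\subsection{Correlation inequalities and normalisation}

For $W\in\R_+^\Lambda$ and $g\in\R^\Lambda$, let $\avg{\cdot}_{W,g}$ be the expectation under the probability
measure proportional to $e^{(g,\varphi)-\frac12(\varphi,W\varphi)}\nu(d\varphi)$. Set
$S_W(x,y)=\avg{\varphi_x\varphi_y}_{W,0}$ and $S=S_0$. Numbers are identified with constant functions,
kernels with integral operators, and $S_s(x)=S_s(0,x)$. Inequalities between fields or kernels are
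pointwise, and $|x|$ is the $\ell^\infty$ distance from $x$ to $0$ in $\Lambda$.

The FKG and Griffiths inequalities and the DSS inequality \cite{ABBD} give, for all $g$ and all $h\ge0$,
\begin{gather}
0\le\avg{\varphi_x;\varphi_y}_{W,g}\le S_W(x,y)\le S(x,y),\label{e:DSS1}\\
\avg{\varphi}_{W,g+h}-\avg{\varphi}_{W,g-h}\le2\avg{\varphi}_{W,h}.\label{e:DSS2}
\end{gather}
The GHS inequality states that $\avg{\varphi_x;\varphi_y}_{W,g}$ is decreasing in $g\ge0$, and the
Lebowitz inequality that the fourth cumulant $u_4$ is nonpositive at $g=0$; see \cite{EMN}. Finally,
Gaussian domination \cite{FSS} states that, for constant $W$ and $h$,
\begin{equation}\label{e:GD}
\avg{e^{(v,\varphi)}}_{W,h}\le e^{\frac12(v,\cG v)}\quad\text{if }\int v=0,\qquad\cG=(-\Delta)^{-1}.
\end{equation}
In particular $0\le\hat S_s(k)\le\min(\chi_s,C/|k|^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:ghs}]
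By the Griffiths inequality it suffices to check \eqref{e:UV} for $\mu=\mu_0$. By
\cite[Proposition~4.1]{BD}, for large $s$ the difference $\chi_s-1/s$ is bounded above by a function which
is integrable at infinity and independent of $\epsilon,L$. Since $\chi_s$ decreases, $\chi_s\le C/s$, and
so $\|S_s\|^2\le Cs^{-1/2}$ by the bound on $\hat S_s$. The skeleton inequality
$u_4(x_1,\dots,x_4)\ge-6\lambda\int\prod_iS_s(x_i,z)\,dz$ of \cite{BFS} now gives
\[
-\partial_s\chi_s=\chi_s^2+\frac12\iint u_4(0,x,y,y)\,dx\,dy\ge\chi_s^2\big(1-3\lambda\|S_s\|^2\big).
\]
Hence $1/\chi_s\ge s-C\sqrt s$ for large $s$, which implies \eqref{e:UV}.
\end{proof}

For the proof of Theorem~\ref{thm:ghs}, replace $\varphi$ by $\sqrt M\varphi$. This changes $\gamma$ and
$\chi$ by factors of $M$. Afterwards \eqref{e:GD} holds with $\cG=M(-\Delta)^{-1}$, and
\begin{equation}\label{e:UV2}
\forall s\ge1,\qquad\chi_s\le s^{-1}+s^{-3/2}.
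\end{equation}
Constants $c,C>0$ depend only on $M$. Let $N$ be the smallest power of two with $N\ge C_0(1+\chi)^2$,
where $C_0=C_0(M)$ is large. We write $\poly$ for a quantity bounded by $N^k$ with $k$ absolute, and
$\negl$ for a \emph{negligible} quantity, meaning one bounded by $e^{-cN}$. We must show that
$1/\gamma\le\poly$ when $L$ and $1/\epsilon$ exceed a fixed power of $N$.

\begin{lemma}\label{lem:decay}
One has $\int e^{c|x|}S_1\le C$, $\|S_1\|\le C$, and $\int e^{2|x|/N}(S+S^2)\le N$.
\end{lemma}

\begin{proof}
Let $y(s)=s^2\int(\cosh(\kappa x_1)-1)S_s(x)\,dx$, where $|x_1|\le L/2$ and $\kappa\le1$. The Lebowitz
inequality gives $-\partial_sS_s\le S_s*S_s$. By the addition formula for $\cosh$, the symmetry of $S_s$
and \eqref{e:UV2},
\[
-y'\le2(\chi_s-1/s)y+y^2/s^2\le(2s^{-3/2}+ys^{-2})y\qquad(s\ge1).
\]
For fixed $\epsilon,L$, expanding in the nearest-neighbour coupling gives
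$y(\infty)=2M^{-1}\epsilon^{-2}(\cosh\kappa\epsilon-1)\le2\kappa^2$. For small $\kappa$ it follows that
$y(1)\le1$, which proves the first bound. Since $d\le3$, the bound on $\hat S_s$ and the
Hausdorff--Young inequality give $\|S_1\|\le C$ and $\|S\|_{L^{5/2}}\le C(1+\chi)$.

We next show that, for $E\subset\Lambda$,
\begin{equation}\label{e:res}
S_W\le S_{W+1_E}+S_{W+1_E}1_ES_W .
\end{equation}
Sample $\varphi$ from $\avg{\cdot}_{W,0}$ and let $g=1_E(\varphi+\xi)$, where $\xi$ is an independent white
noise, i.e., a standard Gaussian vector of $L^2(\Lambda)$. Given $g$, the law of $\varphi$ is
$\avg{\cdot}_{W+1_E,g}$, and
$S_W(x,y)=\E\cov(\varphi_x,\varphi_y|g)+\cov(\E[\varphi_x|g],\varphi_y)$. By \eqref{e:DSS1}, the first term
is at most $S_{W+1_E}(x,y)$, and $(S_{W+1_E}g)_x-\E[\varphi_x|g]$ is increasing in $g$. The FKG inequality
for $(\varphi,\xi)$ gives \eqref{e:res}.

Let $O=\{|x|>r\}$ and $S'=S_{1_O}$. Then \eqref{e:res} and its transpose give
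\[
S\le S'+S'1_OS,\qquad S'\le S_1+S1_{O^c}S_1 .
\]
Let $r_0$ be large and $r\in[r_0,2r_0]$. The second inequality implies
$\int e^{|x|/r_0}S'(0,x)\,dx\le C(1+\chi)$ and
\[
\int_Oe^{|x|/r_0}S'(0,x)\,dx\le Ce^{-cr}+C\int_{|x|\le r}S(x)e^{-c(r-|x|)}\,dx .
\]
The average of the right-hand side over $r$ is at most $C(1+\chi)/r_0$. If $r_0$ is a large multiple of
$1+\chi$, it is therefore at most $1/2$ for some $r$. The first inequality then gives
$\int e^{|x|/r_0}S\le C(1+\chi)$. By H\"older's inequality and the $L^{5/2}$ bound,
$\int e^{|x|/3r_0}S^2\le C(1+\chi)^2$.
\end{proof}

\subsection{The renormalised measure}

We first integrate out the small scales. The following measure is, up to a linear change of variables, the
renormalised measure of the Polchinski flow at unit scale \cite{BBD}.

\begin{definition}
For $h\in\R^\Lambda$, let $\rho_h$ be the law of $g=h+\varphi+\xi$, where $\varphi$ has law
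$\avg{\cdot}_{0,h}$ and $\xi$ is an independent white noise. Set $\rho=\rho_0$ and
\[
m(g)=\E[\varphi|g]=\avg{\varphi}_{1,g},\qquad\Sigma(g)=\nabla m(g),\qquad m^E=\E[\varphi|g_E]\quad(E\subset\Lambda).
\]
Let $\rho_{h,E}=\rho_h(\cdot\,|g_{E^c})$ and $\rho_E=\rho_{0,E}$. The symbols $\var_E$, $\cov_E$, $\ent_E$ refer
to $\rho_E$, and $\cE_E(F)=\rho_E\|\nabla_EF\|^2$.
\end{definition}

Thus $\rho_h\propto e^{(h,g)}\rho$ and $\nabla\log\rho_h=h-g+m(g)$, with $0\le\Sigma\le S_1$. In particular,
the measures $\rho_{h,E}$ satisfy the FKG inequality, and $\rho_h$ is stochastically increasing in $h$. Given
$g_E$, the law of $\varphi$ is $\avg{\cdot}_{1_E,\,g1_E+h1_{E^c}}$, so that $0\le\nabla_ym^E_x\le S(x,y)$.

\begin{lemma}\label{lem:conc}
Let $\pi=\rho_{h,E}$, and let $|\nabla_EF|\le w$ for a deterministic $w$ supported in $E$.
\begin{itemize}
\item[(i)] $|\cov_\pi(F,m_y)|\le(Sw)_y$ and $|\cov_\pi(F,g_y)|\le w_y+(Sw)_y$.
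\item[(ii)] $\log\pi(e^{F-\pi F})\le2N\|w\|^2$. Hence $\var_\pi F\le4N\|w\|^2$ and, for $f>0$,
\[\cov_\pi(f,F)^2\le8N\|w\|^2\,\pi(f)\ent_\pi f.\]
\item[(iii)] For all $U$, one has $\ent_\pi(U^2)\le2e^{2\sqrt N}\pi\|\nabla_EU\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $F_\pm=\frac12((w,g)\pm F)$ are increasing. Hence
$|\cov_\pi(F,G)|\le\cov_\pi((w,g),G)$ for increasing $G$, and (i) follows from \eqref{e:DSS1}. By the FKG
and Jensen inequalities, the centred Laplace transform of $F_\pm$ is at most that of $F_++F_-=(w,g)$. The
latter is at most $e^{Nt^2\|w\|^2/2}$ at $t\in\R$, because \eqref{e:DSS1} holds for all external fields.
Since $F=F_+-F_-$, the Cauchy--Schwarz and entropy inequalities give (ii).

For (iii), let $Y_s=1_E(s\varphi+Z_s)$, where $Z$ is a Brownian motion in $L^2(\Lambda)$, so that $h+Y_1$ has
law $\pi$ on $E$. In its own filtration, $Y$ is a diffusion with drift $\E[\varphi|Y_s,g_{E^c}]$, which is
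$\chi$-Lipschitz by \eqref{e:DSS1}. Thus $Y_1$ is an $e^\chi$-Lipschitz function of a Brownian path, for the
Cameron--Martin norm (cf.\ \cite{MS}). The Gaussian log-Sobolev inequality and $\chi\le\sqrt N$ give (iii).
\end{proof}

We call a random variable \emph{tame} if its subgaussian norm $\|\cdot\|_{\psi_2}$ is at most $\poly$. By
Lemmas~\ref{lem:decay} and~\ref{lem:conc}, if $|h|\le\poly$, then $m^E_x$ is tame under $\rho_h$ for all $E$
and $x$. The next lemma is the argument of \cite{BD}, in the form given by stochastic localisation \cite{CE}.

\begin{lemma}\label{lem:red}
If $\ent_\rho f\le\tau I_\rho(f)$ for all $f>0$, then $\ent_\nu f\le4(1+4\tau)I_\nu(f)$ for all $f>0$.
\end{lemma}

\begin{proof}
Let $\varphi\sim\nu$ and $Y_s=s\varphi+Z_s$. Let $e(s)$ be the mean entropy of $f$ under the conditional law
$\avg{\cdot}_{s,Y_s}$ of $\varphi$. This law is subgaussian with variance parameter $\chi_s$ by
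\eqref{e:DSS1}, so It\^o's formula and the entropy inequality give
\[
-e'(s)=\tfrac12\E\big[\|\avg{f;\varphi}_{s,Y_s}\|^2/\avg{f}_{s,Y_s}\big]\le\chi_se(s).
\]
By \eqref{e:UV2}, $e(1)\le8s\,e(s)$. The Bakry--\'Emery criterion gives
$\limsup_{s\to\infty}s\,e(s)\le\frac12I_\nu(f)$, so $e(1)\le4I_\nu(f)$. Finally,
$\ent_\nu f=e(1)+\ent_\rho\bar f$ with $\bar f(g)=\avg{f}_{1,g}$, and $I_\rho(\bar f)=-2e'(1)\le4e(1)$.
\end{proof}

The measure $\rho$ need not be log-concave. However, the full DSS inequality \eqref{e:DSS2} shows that its
drift contracts large differences. Set $A=160N^3$ and $H=2A$.

\begin{lemma}\label{lem:diss}
There is a symmetric convolution kernel $0\le K\le S_1$ with $\int K\le1-\frac1{4N}$ such that
\[
\forall g,g'\in\R^\Lambda,\qquad|m(g)-m(g')|\le40N^2+K|g-g'| .
\]
\end{lemma}

\begin{proof}
Let $u=10N^2$ and $K=\Sigma(u)$. By monotonicity, \eqref{e:DSS2} and the GHS inequality,
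\[
|m(g)-m(g')|\le m(g\vee g')-m(g\wedge g')\le2m\big(u+\tfrac12|g-g'|\big)\le2m(u)+K|g-g'|,
\]
and $m(u)\le\chi_1u\le2u$. To bound $\int K$, consider the jointly convex function
\[
P(s,t)=L^{-d}\log\nu\big(e^{t\int\varphi-s\|\varphi\|^2/2}\big).
\]
It satisfies $P(s,t)\le P(s,0)+\frac12\chi_st^2$, and
$\partial_s^2P(s,0)\le\frac12\|S\|^2\le N/2$ by the Lebowitz inequality. Let $q=16N^2$, and let
$\bar\chi=q^{-1}+q^{-3/2}\ge\chi_q$. Then
\[
\sigma:=\frac{1-1/q}N+\frac1{q\bar\chi}\ge1+\frac1{2N}.
\]
The point $(1,u)$ is the convex combination of $(0,u/\sigma N)$ and $(q,u/\sigma\bar\chi)$ with weights
$1-1/q$ and $1/q$. Therefore
\[
P(1,u)\le\frac{u^2}{2\sigma}+\Big(1-\frac1q\Big)P(0,0)+\frac1qP(q,0)
\le\frac{u^2}{2\sigma}+P(1,0)+\frac{qN}4 .
\]
The GHS inequality gives $P(1,u)-P(1,0)\ge\frac12u^2\int K$. Hence
$\int K\le1/\sigma+8N^3/u^2\le1-\frac1{4N}$.
\end{proof}

\subsection{The renormalised dynamics}

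The Langevin dynamics in $D\subset\Lambda$ with field $h$ is
\begin{equation}\label{e:SDE}
dg_t=1_D\big[(h-g_t+m(g_t))\,dt+\sqrt2\,dZ_t\big].
\end{equation}
Its semigroup $Q^t_h$ is reversible for $\rho_{h,D}$ and for $\rho_h$, and we write $Q^t=Q^t_0$. Since
$\Sigma\ge0$, the system is cooperative: for fixed noise, $g_t$ is increasing in $g_0$ and in $h$. The Jacobian
$J_t=\nabla_{g_0}g_t$ solves $\dot J_t=1_D(\Sigma(g_t)-1)J_t$, so $0\le J_t\le e^{tS_1}$. The drift is
$C$-Lipschitz, so Bismut's formula gives
\begin{equation}\label{e:bismut}
\|\nabla_DQ^1_hF\|^2\le C\big(Q_h^1(F^2)-(Q_h^1F)^2\big),
\end{equation}
also when $h$ depends on time.

Suppose that $g,g'$ agree off $D$ and solve \eqref{e:SDE} with the same noise, except that $g$ has an extra
drift $b_t$. Lemma~\ref{lem:diss} then gives
\begin{equation}\label{e:sync}
|g_t-g'_t|\le A+e^{-t(1-K)}|g_0-g_0'|+\int_0^te^{-(t-s)(1-K)}|b_s|\,ds .
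\end{equation}
Whenever we consider a probability measure $U^2\rho_D$, we take $U$ smooth, positive and constant outside a
compact set. The quadratic inequalities in $U$ that we derive extend to $H^1$ by density.

\begin{lemma}\label{lem:coup}
Let $\pi=U^2\rho_D$ be a probability measure, $b=2\nabla_D\log U$, and $I=\pi\|b\|^2=4\cE_D(U)$. There is a
coupling of $g\sim\pi$ and $g'\sim\rho_D$ such that $v=(|g-g'|-A)_+$ satisfies
\[
\E\|v\|^2\le16N^2I,\qquad\E(a,v)\le8N\pi\big((a,|b|)\big),
\]
the second bound for every $a\ge0$ with $Ka\le(1-\frac1{8N})a$.
\end{lemma}

\begin{proof}
The measure $\pi$ is invariant for \eqref{e:SDE} with $h=0$ and extra drift $b(g_t)$. Start $g$ from $\pi$ and
$g'$ from $\rho_D$, apply \eqref{e:sync}, and take a subsequential limit in law as $t\to\infty$.
\end{proof}

For a unit cube $\square=z+[0,1)^d$ with $z\in\Z^d$, let $\Phi_\square(g)=(g,1_\square)$.

\begin{lemma}\label{lem:grad}
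Let $\square\subset D$ and $\Psi=Q_{h_1}^{t_1}\cdots Q_{h_k}^{t_k}\Phi_\square$, with $t=\sum t_i$. Uniformly in
$D$, $k$, the $h_i$ and the $t_i$,
\[
0\le\nabla_x\Psi\le Ce^{Ct-c\dist(x,\square)}\quad(x\in\Lambda),\qquad
\|\nabla_D\Psi\|\le\poly,\qquad\nabla_x\Psi\le\poly\quad(x\in D).
\]
\end{lemma}

\begin{proof}
The first bound follows from $0\le J_t\le e^{tS_1}$ and Lemma~\ref{lem:decay}. It implies the second for
$t\le1$. By \eqref{e:sync}, $|\Psi(g)-\Psi(g')|\le A+\|g-g'\|$ if $g=g'$ off $D$. By inf-convolution, $\Psi$
is thus the sum of a $1$-Lipschitz function of $g_D$ and a function bounded by $A$. Splitting off the first
unit of time and using \eqref{e:bismut} for the bounded part gives the second bound for $t\ge1$.

For $x\in D$, Duhamel's formula for $J$ and $\|S_1\|\le C$ give
\begin{equation}\label{e:duhamel}
\nabla_xQ^t\Phi_\square\le e^{-t}+C\int_0^te^{-s}\,Q^s\|\nabla_DQ^{t-s}\Phi_\square\|\,ds,
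\end{equation}
and likewise for time-dependent fields. This proves the third bound.
\end{proof}

\subsection{Mixing of a marginal via translations}\label{sec:transl}

Write $B_r=[-r,r)^d\cap\Lambda$, and let $R=N^2$ and $B=B_R$. In this section $h$ is a constant with
$|h|\le H$, and $\tilde\rho$ is the law of $g_B$ under $\rho_h$. Its Langevin semigroup $\tilde Q^t$ has drift
$h-g_B+m^B$. In the variable $y=g_B-h$, the density of $\tilde\rho$ with respect to white noise on $B$ is
\[
e^{\ell(y)}=\big\langle e^{(y,\varphi_B)-\frac12\|\varphi_B\|^2}\big\rangle_{0,h},\qquad\nabla\ell=1_Bm^B .
\]

Translations do not act continuously on white noise in the $L^2$ norm, so we first show that the high
frequencies can be averaged out. For dyadic $\delta\in[\epsilon,1]$, partition $B$ into cubes of side $\delta$. Let
$\Pi$ be the orthogonal projection onto the functions that are supported in $B$ and constant on these cubes,
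and let $\Pi^\perp=1_B-\Pi$.

\begin{lemma}\label{lem:high}
If $\delta=N^{-k}$ with $k$ a large absolute integer, then
$\tilde\rho(\|\Pi^\perp m^B\|>\delta^{1/8})\le\negl$.
\end{lemma}

\begin{proof}
On the range of $\Pi^\perp$, the form $\cG$ is bounded by $M$ times the inverse of the direct sum of the
Neumann Laplacians of the $\delta$-cubes. The nonzero eigenvalues of each of these are at least
$c|j|^2/\delta^2$, with $j\in\mathbb N_0^d\setminus\{0\}$. As $d\le3$,
\[
\|\cG^{1/2}\Pi^\perp\cG^{1/2}\|_{\rm op}\le C\delta^2,\qquad
\|\cG^{1/2}\Pi^\perp\cG^{1/2}\|^2_{\rm HS}\le CR^d\delta^{4-d}.
\]
Let $\Pi_0,\Pi_0^\perp$ be the projections for a small constant side length $\delta_0$, and set
$O=\Pi_0^\perp+\delta^{-1/2}\Pi^\perp$. Then $X=\cG^{1/2}O\cG^{1/2}$ satisfies $\|X\|_{\rm op}\le\frac12$ and
$\|X\|_{\rm HS}^2\le CR^d$. Let $\varphi,\varphi'$ be independent with law $\avg{\cdot}_{0,h}$, and let $\xi$ be
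an independent white noise. Using \eqref{e:GD} twice,
\begin{equation}\label{e:overlap}
\E e^{(\varphi,O\varphi')}\le\E e^{\frac12\|\cG^{1/2}O\varphi\|^2}=\E e^{(O\cG^{1/2}\xi,\varphi)}
\le\E e^{\frac12\|X\xi\|^2}\le e^{CR^d}.
\end{equation}
Now $\|\Pi^\perp m^B\|^2$ is the mean of $(\varphi,\Pi^\perp\varphi')$ for two conditionally independent
samples given $y$. By Jensen's inequality, with $y,\varphi,\varphi'$ independent on the right-hand side and
$y$ a white noise on $B$,
\begin{align*}
\tilde\rho\big(e^{\ell-\|\Pi_0y\|^2+\delta^{-1/2}\|\Pi^\perp m^B\|^2}\big)
&\le\E\,e^{\delta^{-1/2}(\varphi,\Pi^\perp\varphi')-\|\Pi_0y\|^2+(y,\varphi_B+\varphi'_B)
-\frac12\|\varphi_B\|^2-\frac12\|\varphi'_B\|^2}\\
&\le\E e^{(\varphi,O\varphi')}.
\end{align*}
In the last step we integrated over $\Pi_0^\perp y$ and used that the $\Pi_0$ part of the exponent is nonpositive.

Let $u=\delta^{-1/8}$. We have $\tilde\rho(\ell<-u)\le e^{-u}$. The vector $\Pi_0y$ has $CR^d$ tame
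coordinates and does not depend on $k$, so $\tilde\rho(\|\Pi_0y\|^2>u)\le\negl$ for large $k$. By Markov's
inequality and \eqref{e:overlap}, the probability in the statement is at most
$\negl+\exp(2u+CR^d-\delta^{-1/4})$.
\end{proof}

Fix such a $\delta$ with $k\ge20$, and assume that $\epsilon\le\delta^{d+2}$ and $L\ge10R$. For an event
$\cA\subset\R^B$, let $\partial(\cA)=\tilde\rho(1_\cA\tilde Q^11_{\cA^c})$.

\begin{proposition}[No bottlenecks]\label{prop:iso}
For every event $\cA$,
\[
\tilde\rho(\cA)\tilde\rho(\cA^c)\le\poly\cdot\partial(\cA)+\negl .
\]
\end{proposition}

\begin{proof}
\emph{Smoothing.} Let $F=\min(1,(3\tilde Q^11_\cA-1)_+)$. The drift of $\tilde Q$ is $\sqrt N$-Lipschitz, so
Bismut's formula at time $N^{-1/2}$ shows that $F$ is $N$-Lipschitz. Since
$\tilde\rho|1_\cA-\tilde Q^11_\cA|=2\partial(\cA)$, the events $\{F\ne1_\cA\}$ and $\{\nabla F\neq0\}$ each have
probability at most $6\partial(\cA)$.

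\emph{Averaging the high frequencies.} Let $\bar F$ be the Gaussian average of $F$ over $\Pi^\perp y$. It is
an $N$-Lipschitz function of $\Pi y$. Let $\mathcal N$ be the Ornstein--Uhlenbeck generator in $\Pi^\perp y$,
and set $G=F-\bar F$ and $u=(-\mathcal N)^{-1}G$. Mehler's formula gives $\|\Pi^\perp\nabla u\|\le N$. Let
$\psi$ be the odd function which is $0$ on $[0,\frac1{10}]$, is $1$ on $[\frac15,\infty)$, and is affine in
between. Gaussian integration by parts gives
\[
\tilde\rho\big(\psi(G)G\big)=\tilde\rho\big(\psi'(G)(\nabla F,\Pi^\perp\nabla u)\big)
+\tilde\rho\big(\psi(G)(m^B,\Pi^\perp\nabla u)\big).
\]
The left-hand side is at least $\frac1{10}\tilde\rho|\psi(G)|$. The first term on the right is at most
$60N^2\partial(\cA)$. By Lemma~\ref{lem:high}, tameness of $m^B$ and $N\delta^{1/8}\le\frac1{20}$, the second is
at most $\frac1{20}\tilde\rho|\psi(G)|+\negl$. Therefore
\begin{equation}\label{e:round}
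\tilde\rho\big(|1_\cA-\bar F|>\tfrac15\big)\le\poly\cdot\partial(\cA)+\negl .
\end{equation}

\emph{Translating.} Let $g\sim\rho_h$ and $\delta'=\delta^{d+2}$. For $0\le j\le n_0=3R/\delta'$, let $g^j$ be the
restriction of $g_{\cdot+j\delta'e_1}$ to $B$. Each $g^j$ has law $\tilde\rho$. The $(2R/\delta)^d$ coordinates
of $\Pi(g^{j+1}-g^j)$ are centred and of the form $(g,w)$ with $\|w\|^2=2\delta'/\delta$. By
Lemma~\ref{lem:conc}, outside an event of negligible probability,
\[
\|\Pi(g^{j+1}-g^j)\|^2\le(2R/\delta)^dN^2\delta'/\delta\le1/(4N^2).
\]
In this case $|\bar F(g^{j+1})-\bar F(g^j)|\le\frac12$. Then $1_\cA(g^{j+1})=1_\cA(g^j)$, unless $g^j$ or $g^{j+1}$
lies in the event in \eqref{e:round}. Summing over the polynomially many $j$,
\begin{equation}\label{e:cross}
\rho_h\big(1_\cA(g^0)\ne1_\cA(g^{n_0})\big)\le\poly\cdot\partial(\cA)+\negl .
\end{equation}

\emph{Decorrelation.} The variable $X=1_\cA(g^{n_0})$ depends on $g_{B'}$, where $B'=B+3Re_1$. For $x\in B$,
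\[
\nabla_x\rho_h(X|g_B)=\cov(X,m_x^{B\cup B'}|g_B).
\]
By Lemma~\ref{lem:conc}, the square of this is at most $4N\int_{B'}S(x,y)^2dy\le\negl$. By the same lemma,
$\rho_h(X|g_B)$ has negligible variance. The left-hand side of \eqref{e:cross} is thus at least
$2\tilde\rho(\cA)\tilde\rho(\cA^c)-\negl$.
\end{proof}

\begin{lemma}\label{lem:marg}
There is an integer $T_0$ with $N^2\le T_0\le\poly$ such that, for all unit cubes $\square\subset B$,
\[
\tilde\rho\big|\tilde Q^{T_0}\Phi_\square-\rho_h(\Phi_\square)\big|\le\negl .
\]
\end{lemma}

\begin{proof}
We use Cheeger's argument with an additive error, as in \cite{LoS}. Write the bound of
Proposition~\ref{prop:iso} as $k_0\partial(\cA)+\eta$ with $k_0\ge1$. Let $|f|\le1$, and let $f_\pm$ be the
positive and negative parts of $f$ minus its median. Let $g_t$ be the stationary $\tilde Q$-process.
Integrating over the level sets of $f_\pm^2$,
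\[
\tfrac12\tilde\rho(f_\pm^2)\le\tfrac{k_0}2\E|f_\pm^2(g_0)-f_\pm^2(g_1)|+4\eta
\le k_0\,\tilde\rho(f_\pm^2)^{1/2}\big(\E|f_\pm(g_0)-f_\pm(g_1)|^2\big)^{1/2}+4\eta .
\]
Hence $\var f\le8k_0^2(\var f-\var\tilde Q^{1/2}f)+32\eta$. By iteration,
$\var\tilde Q^{j/2}f\le e^{-j/8k_0^2}+32\eta$. Since $\Phi_\square$ is tame, it can be truncated at a polynomial
level with negligible error.
\end{proof}

\subsection{Comparison principle}\label{sec:comp}

We now fix the remaining parameters, all of which are polynomial in $N$, and assume $L\ge10T^2$:
\[
n=4HNT_0^d,\qquad T_1=nT_0,\qquad T=4T_1+2,\qquad D=B_{4T^2}.
\]
From now on $Q$ refers to this domain $D$. The marginal and the true dynamics are not ordered. However, both
lie essentially below a third dynamics, which has a strong positive field near the boundary of the box and
almost the same equilibrium at its centre.

\begin{proposition}[Equilibrium initial condition]\label{prop:eq}
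For constant $|h|\le H$ and $\square\subset B_{3T^2}$,
\[
\|Q_h^{T_0}\Phi_\square-\rho_h(\Phi_\square)\|_{L^2(\rho_h)}\le\negl .
\]
\end{proposition}

\begin{proof}
In this proof, $B\subset D$ is the translate of $B_R$ centred at a corner of $\square$, and $B'$ is the
concentric box of half its side. Start from $\tilde g_0=g\sim\rho_h$ and solve
\[
d\tilde g_t=1_D\big[(h-\tilde g_t+1_Bm^B(\tilde g_t))\,dt+\sqrt2\,dZ_t\big].
\]
On $B$ this is the stationary $\tilde Q$-process. We claim that, for all $x$ and $t$,
\begin{equation}\label{e:hybrid}
\|m_x(\tilde g_t)-m^B_x(\tilde g_t)\|_{\psi_2}\le\poly\cdot e_x,\qquad
e_x=\int_{B^c}S(x,y)\,dy+\Big(\int_{B^c}S(x,y)^2dy\Big)^{1/2}.
\end{equation}

To see this, realise $g$ as the value at time $0$ of the stationary Langevin dynamics in $B^c$, run over
negative times. Solving the linear part gives $g_{B^c}=h+\zeta+v$. Here $\zeta$ is a white noise independent
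of $g_B$, and $v_y=\int_0^\infty e^{-s}m_y(g_{-s})\,ds$ is tame. Consequently $\tilde g_t=h+\zeta_t+v_t$ on $B^c$,
where $|v_t|\le|v|$ and $\zeta_t$ is a white noise independent of $(\tilde g_t)_B$. Let
$\bar m_x(g_B)=\E_\zeta m_x(g_B,h+\zeta)$. The bound $0\le\Sigma\le S$ and Gaussian concentration give
$\|(m_x-\bar m_x)(\tilde g_t)\|_{\psi_2}\le\poly\cdot e_x$. Taking $t=0$ and conditioning on $g_B$ gives the
same bound for $m_x^B-\bar m_x$ under $\tilde\rho$, which is the law of $(\tilde g_t)_B$. This proves
\eqref{e:hybrid}.

By \eqref{e:hybrid}, the variable $(1_Bm^B-m)_x(\tilde g_t)$ is tame for every $x$, and it is negligible in
$L^1$ for $x\in B'$. We can therefore choose a field $k=\poly\cdot1_{\Lambda\setminus B'}\ge0$ such that
$\E\big((1_Bm^B-m)_x(\tilde g_t)-k_x\big)_+\le\negl$ for all $x,t$. Let $u_t=Q_{h+k}^t\Phi_\square$ and
$u=u_{T_0}$. By It\^o's formula,
\[
\tilde Q^{T_0}\Phi_\square(g_B)-u(g)=\int_0^{T_0}
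\E\big[(1_Bm^B-m-k,\nabla_Du_{T_0-t})(\tilde g_t)\,\big|\,g\big]\,dt .
\]
Since $0\le\nabla_xu_t\le\poly$ on $D$, we get $\rho_h(\tilde Q^{T_0}\Phi_\square-u)_+\le\negl$. With
$\alpha=\rho_h(\Phi_\square)$, Lemma~\ref{lem:marg} then gives $\rho_h(\alpha-u)_+\le\negl$.

On the other hand, $u$ is increasing, so
\[
\rho_h(u)\le\rho_{h+k}(u)=\rho_{h+k}(\Phi_\square)\le\alpha+(1_\square,Sk)\le\alpha+\negl .
\]
It follows that $\rho_h(u-\alpha)_+\le\negl$. The function $Q_h^{T_0}\Phi_\square$ is at most $u$ and has mean
$\alpha$, so it is negligibly close to $\alpha$ in $L^1(\rho_h)$. Its $L^4$ norm is at most $\poly$, and
interpolation finishes the proof.
\end{proof}

To leave equilibrium we lower the field in small steps. This can only delay the descent, in the spirit of
the censoring inequality \cite{PW}. Set
\[
\psi_\square=Q^{T_1}\Phi_\square,\qquad
\Theta(g)=\sum_{\square\subset B_{T^2}}\big(|\psi_\square(g+H1_D)|+|\psi_\square(g-H1_D)|\big).
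\]

\begin{proposition}[Shifted initial condition]\label{prop:anneal}
One has $\rho(\Theta)\le\negl$.
\end{proposition}

\begin{proof}
Let $\kappa=H/n$ and $h_j=H-j\kappa$, and set $\pi_j=\rho_{h_{j-1}}Q_{h_j}^{T_0}$. By monotonicity,
$\rho_{h_j}\preceq\pi_j\preceq\rho_{h_{j-1}}$ in the stochastic order. Thus
$0\le(\pi_j-\rho_{h_j})(\Phi_\square)\le\poly$ for every $\square$. We claim that
\begin{equation}\label{e:step}
(\pi_j-\rho_{h_j})(\Phi_\square)\le\negl\qquad(\square\subset B_{3T^2}).
\end{equation}
Write $h=h_j$ and $u=Q_h^{T_0}\Phi_\square$, and let $E$ be the translate of $B_{T_0^2}$ centred at a corner of
$\square$. The density of $\rho_{h+\kappa1_E}$ with respect to $\rho_h$ has second moment at most
$e^{N\kappa^2(2T_0^2)^d}\le e$. Hence $(\rho_{h+\kappa1_E}-\rho_h)(u)\le\negl$ by Proposition~\ref{prop:eq}. By
Lemmas~\ref{lem:decay}, \ref{lem:conc}(i) and~\ref{lem:grad}, with $w_x=Ce^{CT_0-c\dist(x,\square)}$,
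\[
(\rho_{h+\kappa}-\rho_{h+\kappa1_E})(u)\le\kappa(w+Sw,1_{E^c})\le\poly\cdot e^{CT_0-2T_0^2/N}\le\negl .
\]
This proves \eqref{e:step}.

Now let $\square\subset B_{T^2}$ and $\Psi_j=Q_{h_{j+1}}^{T_0}\cdots Q_{h_n}^{T_0}\Phi_\square$. Since $h_j\ge0$ and
$\rho(\Phi_\square)=0$,
\[
\rho_H(\psi_\square)\le\rho_H(\Psi_0)=\sum_{j=1}^n(\pi_j-\rho_{h_j})(\Psi_j).
\]
By Lemma~\ref{lem:grad}, $\nabla\Psi_j\le w$ for a function $w$ that is constant on unit cubes, is at most
$\poly$ on $B_{3T^2}$, and has negligible integral outside $B_{3T^2}$. As $(w,g)-\Psi_j$ is increasing, the
$j$-th term is at most $(\pi_j-\rho_{h_j})((w,g))$, which is negligible by \eqref{e:step}.

If $g\sim\rho$, the law of $g+H1_D$ is dominated by $\rho_H$, so $\E\psi_\square(g+H1_D)\le\negl$. Moreover
$\psi_\square(g+H1_D)\ge\psi_\square(g)$, and $\E|\psi_\square(g)|\le\negl$ by Proposition~\ref{prop:eq}. Thus
$\E|\psi_\square(g+H1_D)|\le\negl$. The other sign follows by symmetry.
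\end{proof}

\subsection{Local Poincar\'e inequality}

Let again $B=B_R$, and set $a(y)=e^{-|y|/T^2}$ and $\cE_a(F)=\int a(y)\rho((\nabla_yF)^2)\,dy$. The function
$\beta=\rho_D(\Theta)$ depends only on the boundary condition $g_{D^c}$. We call this boundary condition
\emph{good} if $\beta\le e^{-N^{2/3}}$, and \emph{bad} otherwise.

\begin{lemma}[Good boundary conditions]\label{lem:good}
If $g_{D^c}$ is good, then $\rho_D(\var_BF)\le\poly\cdot\cE_D(F)$ for all $F$.
\end{lemma}

\begin{proof}
For $x\in B$, let $r_x=\sum_{\square\subset D}\nabla_xQ^T\Phi_\square$. We first show that, for all $U$,
\begin{equation}\label{e:response}
\rho_D(U^2r_x)\le e^{-N^{2/3}/5}\big(\rho_D(U^2)+\cE_D(U)\big).
\end{equation}
We may assume that $\pi=U^2\rho_D$ is a probability measure. Run the coupling of Lemma~\ref{lem:coup} for a
further time $s\ge T_1$, with no extra drift. By \eqref{e:sync}, $|g_s-g'_s|\le H1_D+v'$ with
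$\E\|v'\|\le\negl\cdot\sqrt I$. For $\square\subset B_{T^2}$, the function $\psi_\square$ is increasing and
$\poly$-Lipschitz in $g_D$, so $|\psi_\square(g_s)|\le\Theta(g'_s)+\poly\cdot\|v'\|$. It follows that
\begin{equation}\label{e:L1}
\pi Q^s|Q^t\Phi_\square|\le\beta+\negl\cdot\sqrt I\qquad(s\ge0,\ t\ge2T_1).
\end{equation}
Under $Q^1(g,\cdot)$, the centred third absolute moment of a $\poly$-Lipschitz function is at most $\poly$, by
Gaussian concentration. Hence \eqref{e:bismut} and the Cauchy--Schwarz inequality give
\[
\|\nabla_DQ^{t+1}\Phi_\square\|\le\poly\cdot(Q^1|Q^t\Phi_\square|)^{1/4}.
\]
Insert this in \eqref{e:duhamel} for $s\le T/2$, and use Jensen's inequality and \eqref{e:L1}. By
Lemma~\ref{lem:grad}, the times $s>T/2$ and the cubes outside $B_{T^2}$ contribute a negligible amount. We obtain
$\pi(r_x)\le\poly\cdot(\beta+\negl)^{1/4}(1+I)$, which implies \eqref{e:response}.

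Let $u_x=\nabla_xQ^TF$. Along the $\rho_D$-stationary process,
$u_x(g_0)=\E[\int_DJ_T(y,x)\nabla_yF(g_T)\,dy\,|\,g_0]$. Since $J_T\ge0$, the Cauchy--Schwarz inequality gives
\[
\Big(\int_B\rho_D(u_x^2)\,dx\Big)^2\le\int_B\rho_D(u_x^2r_x)\,dx\ \cdot\
\E\int_D(\nabla_yF(g_T))^2(J_T1_B)_y\,dy .
\]
The reversed path has the same law, and its Jacobian on $D$ is the adjoint of $J_T$. Thus
$\E[(J_T1_B)_y|g_T]=\sum_{\square\subset B}\nabla_yQ^T\Phi_\square(g_T)\le\poly$, and the second factor is at
most $\poly\cdot\cE_D(F)$. With $\mathcal L$ the generator of $Q$, Bochner's formula and
$\|\Sigma\|_{\rm op}\le2$ give
\[
\int_D\big(\rho_D(u_x^2)+\cE_D(u_x)\big)\,dx\le\rho_D\big((\mathcal LQ^TF)^2\big)+2\cE_D(Q^TF)\le3\cE_D(F).
\]
Applying \eqref{e:response} with $U=u_x$ to the first factor, we conclude that
\[
\rho_D\|\nabla_BQ^TF\|^2\le e^{-N^{2/3}/11}\cE_D(F).
\]
This gain outweighs the constant $e^{2\sqrt N}$ of Lemma~\ref{lem:conc}(iii), so
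$\rho_D(\var_BQ^TF)\le\cE_D(F)$. Finally, $\rho_D((F-Q^TF)^2)\le T\cE_D(F)$ by the spectral theorem.
\end{proof}

\begin{lemma}[Bad boundary conditions]\label{lem:bad}
For all $U$, one has $\rho(U^21_{\rm bad})\le\negl\cdot(\rho(U^2)+\cE_a(U))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:grad}, $|\nabla_y\Theta|\le w_y=\poly\cdot e^{-2(|y|-2T^2)/N}$ for all $y$. By
Lemma~\ref{lem:decay}, $Sw\le Nw$. For $y\notin D$, Lemma~\ref{lem:conc}(i) therefore gives
\[
|\nabla_y\beta|=|\rho_D(\nabla_y\Theta)+\cov_D(\Theta,m_y)|\le\poly\cdot e^{-|y|/N}\le\negl\cdot a(y).
\]
Also $Ka\le(1-\frac1{4N}+CT^{-2})a\le(1-\frac1{8N})a$. Let $\pi=U^2\rho$ be a probability measure. By
Lemma~\ref{lem:coup}, applied on all of $\Lambda$, and by Proposition~\ref{prop:anneal},
\[
\pi(\beta)\le\rho(\beta)+\negl\cdot\E(a,A+v)\le\negl\cdot(1+\cE_a(U)).
\]
The claim follows since $1_{\rm bad}\le e^{N^{2/3}}\beta$.
\end{proof}

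\begin{proposition}\label{prop:local}
For all $F$, both $\rho(\var_BF)$ and $\rho(\ent_BF^2)$ are at most $\poly\cdot\cE_a(F)$.
\end{proposition}

\begin{proof}
Let $U=F-\rho_BF$. For $y\notin B$ we have $\nabla_y\rho_BF=\rho_B\nabla_yF+\cov_B(F,m_y)$, and
$\var_Bm_y\le\poly$. Hence $\cE_a(U)\le C\cE_a(F)+\poly\cdot\rho(U^2)$. Since $a\ge e^{-4}$ on $D$,
Lemmas~\ref{lem:good} and~\ref{lem:bad} give
\[
\rho(U^2)\le\poly\cdot\cE_a(F)+\negl\cdot\rho(U^2),
\]
which proves the first bound.

By Lemma~\ref{lem:coup} on $B$, a probability measure with Fisher information $I$ relative to $\rho_B$ is at
Wasserstein distance $W_2\le\poly\cdot(1+\sqrt I)$ from it. The Hessian of $-\log\rho_B$ is at least $-1$, so the
HWI inequality \cite{OV} bounds the relative entropy by $W_2\sqrt I+\frac12W_2^2$. Thus
$\ent_BU^2\le\poly\cdot(\cE_B(U)+\rho_B(U^2))$. The second bound now follows from the first and Rothaus's
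inequality $\ent_BF^2\le\ent_BU^2+2\var_BF$; see \cite[Lemma~5.1.4]{BGL}.
\end{proof}

\subsection{Martingale decomposition and proof of Theorem~\ref{thm:ghs}}

It remains to bound the entropy by local entropies. Let $B(x,k)=\{y:|y-x|\le k\}$.

\begin{lemma}\label{lem:LY}
For all $f>0$,
\[
\ent_\rho f\le2I_\rho(f)+CN^3\sum_{k\ge1}e^{-k/N}\int\rho(\ent_{B(x,k)}f)\,dx .
\]
\end{lemma}

\begin{proof}
Order the sites of $\Lambda$, and let $\cF_x=\sigma(g_y:y\ge x)$ and $f_x=\rho(f|\cF_x)$. Given $(g_y)_{y>x}$, the
variable $\epsilon^{d/2}g_x$ has a potential with second derivative
\[
1-\epsilon^d\var(\varphi_x|\cF_x)\ge1-\epsilon^dS(0)\ge1-\epsilon^{d/2}\|S\|\ge\tfrac12 .
\]
The chain rule for the entropy and the Bakry--\'Emery criterion give
\[
\ent_\rho f\le\int\rho\Big(\frac{(\nabla_xf_x)^2}{f_x}\Big)dx,\qquad
\nabla_xf_x=\rho(\nabla_xf|\cF_x)+\cov(f,m_x|\cF_x).
\]
By the Cauchy--Schwarz inequality, the first term of $\nabla_xf_x$ contributes at most $2I_\rho(f)$.

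For the second, let $E_k=\{y<x\}\cap B(x,k)$ and $X_k=\rho_{E_k}(m_x)=m_x^{\Lambda\setminus E_k}$. Then
\[
\cov(f,m_x|\cF_x)=\sum_{k\ge0}\rho\big(\cov_{E_{k+1}}(f,X_k)\,\big|\,\cF_x\big).
\]
On $E_{k+1}$ we have $|\nabla_yX_k|\le S(x,y)1_{|y-x|>k}$. Lemmas~\ref{lem:decay} and~\ref{lem:conc}(ii) give
\[
\cov_{E_{k+1}}(f,X_k)^2\le8N^2e^{-2k/N}\rho_{E_{k+1}}(f)\ent_{E_{k+1}}f .
\]
By the Cauchy--Schwarz inequality again,
\[
\cov(f,m_x|\cF_x)^2\le CN^3f_x\sum_{k\ge1}e^{-k/N}\rho(\ent_{E_k}f|\cF_x).
\]
The claim follows because $\rho(\ent_Ef)$ is increasing in $E$.
\end{proof}

\begin{proof}[Conclusion of the proof]
Consider the sum in Lemma~\ref{lem:LY}. For $k<N^2$ we have $B(x,k)\subset x+B$. Proposition~\ref{prop:local},
translation invariance and $\int a\le\poly$ bound the contribution of these $k$ by $\poly\cdot I_\rho(f)$. By
Lemma~\ref{lem:conc}(iii), the remaining terms contribute at most
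\[
CN^3e^{2\sqrt N}\sum_{k\ge N^2}k^de^{-k/N}I_\rho(f)\le I_\rho(f).
\]
Thus $\ent_\rho f\le\poly\cdot I_\rho(f)$, and Lemma~\ref{lem:red} gives $1/\gamma\le\poly$. The only
conditions imposed on the torus were $\epsilon\le\delta^{d+2}$ and $L\ge10T^2$. Both hold once
$\min(L,1/\epsilon)$ exceeds a fixed power of $N$. Since $N\le C(1+\chi)^2$, this proves
Theorem~\ref{thm:ghs}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBD} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau, and B.~Dagallier.
The Ding--Song--Sun inequality for a class of even ferromagnets. arXiv:2609.08980, 2026.

\bibitem{ShG} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau, and B.~Dagallier.
Log-Sobolev inequality for the sinh-Gordon model. arXiv:2609.28091, 2026.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux.
\emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau.
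Spectral gap critical exponent for Glauber dynamics of hierarchical spin models.
\emph{Comm. Math. Phys.} 373, 2020.

\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau, and B.~Dagallier.
Stochastic dynamics and the Polchinski equation: an introduction. \emph{Probab. Surv.} 21, 2024.

\bibitem{BDIsing} R.~Bauerschmidt and B.~Dagallier.
Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem{BD} R.~Bauerschmidt and B.~Dagallier.
Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures.
\emph{Comm. Pure Appl. Math.} 77, 2024. arXiv:2202.02295.

\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich, and A.~Sokal.
The random-walk representation of classical spin systems and correlation inequalities. II. The skeleton
inequalities. \emph{Comm. Math. Phys.} 91, 1983.

\bibitem{CGW} A.~Chandra, T.~Gunaratnam, and H.~Weber.
Phase transitions for $\phi^4_3$. \emph{Comm. Math. Phys.} 392, 2022.

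\bibitem{CE} Y.~Chen and R.~Eldan.
Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS}, 2022.

\bibitem{DSS} J.~Ding, J.~Song, and R.~Sun.
A new correlation inequality for Ising models with external fields.
\emph{Probab. Theory Related Fields} 186, 2023.

\bibitem{EMN} R.~Ellis, J.~Monroe, and C.~Newman.
The GHS and other correlation inequalities for a class of even ferromagnets.
\emph{Comm. Math. Phys.} 46, 1976.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer.
Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand.
On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.

\bibitem{Ho} F.-H.~Ho.
The Ding--Song--Sun inequality via a maximum principle. arXiv:2609.10528, 2026.

\bibitem{HH} P.~Hohenberg and B.~Halperin.
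Theory of dynamic critical phenomena. \emph{Rev. Mod. Phys.} 49, 1977.

\bibitem{Hol} R.~Holley.
Possible rates of convergence in finite range, attractive spin systems. \emph{Contemp. Math.} 41, 1985.

\bibitem{LoS} L.~Lov\'asz and M.~Simonovits.
Random walks in a convex body and an improved volume algorithm.
\emph{Random Structures Algorithms} 4, 1993.

\bibitem{LY} S.~L.~Lu and H.-T.~Yau.
Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics.
\emph{Comm. Math. Phys.} 156, 1993.

\bibitem{LS} E.~Lubetzky and A.~Sly.
Critical Ising on the square lattice mixes in polynomial time. \emph{Comm. Math. Phys.} 313, 2012.

\bibitem{MS} D.~Mikulincer and Y.~Shenfeld.
The Brownian transport map. \emph{Probab. Theory Related Fields} 190, 2024.

\bibitem{OV} F.~Otto and C.~Villani.
Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality.
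\emph{J. Funct. Anal.} 173, 2000.

\bibitem{PW} Y.~Peres and P.~Winkler.
Can extra updates delay mixing? \emph{Comm. Math. Phys.} 323, 2013.

\end{thebibliography}

\end{document}
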